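\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{mainthm}{Theorem 1}
\newtheorem*{applthm}{Theorem 4}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title[Murasugi's conjecture on centers]{Groups of positive deficiency satisfy Murasugi's conjecture on centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Murasugi's conjecture of 1965: a finitely presented group of deficiency at least $2$ has trivial center, and a group of deficiency $1$ other than $\Z^2$ has trivial or infinite cyclic center. More generally, we show that in a group of positive deficiency, every non-trivial finitely generated normal subgroup of infinite index is free and has virtually free quotient. In particular there are no non-trivial finite normal subgroups, which answers a question of Hillman and Schmidt. We apply this to surgery on links in Seifert fibered spaces.
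\end{abstract}

\maketitle

\section{Introduction}

This paper concerns \emph{Murasugi's conjecture} \cite{Mu65} on the centers of finitely presented groups. The \emph{deficiency} $\df(G)$ of such a group is the largest value, over all finite presentations, of the number of generators minus the number of relators. The conjecture predicts that a group with non-trivial center has $\df(G)\leq 1$, with equality only if the center is infinite cyclic or $G\cong\Z^2$. Murasugi verified it for one-relator groups \cite{Mu64} and for classical link groups \cite{Mu65}. Groups with infinite center can be handled by $\ell^2$-methods, see \cite[Theorem 2.5]{Hi}, but this leaves the possibility of a non-trivial finite center.

Hillman and Schmidt \cite{HS} proved the pro-$p$ analogue of the conjecture, as a consequence of a structure theorem for finitely generated normal subgroups. They left open whether a discrete group of positive deficiency can have a non-trivial finite normal subgroup. Our main result answers this question and establishes their structure theorem for discrete groups.

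\begin{theorem}\label{main}
Let $G$ be a finitely presented group with $\df(G)\geq 1$, and let $N$ be a non-trivial finitely generated normal subgroup of infinite index. Then $\df(G)=1$, $\cd G=2$, the group $N$ is free, and $G/N$ is virtually free. Moreover, either $N\cong \Z$ or $G/N$ is virtually $\Z$.
\end{theorem}

A group of positive deficiency maps onto $\Z$, so its finite subgroups have infinite index. Thus none of them is normal, apart from the trivial one. We obtain the conjecture in full.

\begin{corollary}\label{murasugi}
Let $G$ be a finitely presented group with non-trivial center. Then $\df(G)\leq 1$. If $\df(G)=1$, then either the center is infinite cyclic or $G\cong\Z^2$.
\end{corollary}

In higher deficiency, we can exclude all amenable normal subgroups.

\begin{corollary}\label{deftwo}
A finitely presented group of deficiency at least $2$ has no non-trivial amenable normal subgroup. It embeds in its abstract commensurator and is $C^*$-simple.
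\end{corollary}

Parts of Theorem \ref{main} were known under further hypotheses. The closest results are the following.

\begin{itemize}
\item If $N$ is infinite, then $\df(G)=1$ and $\cd G=2$, by work of Gaboriau \cite{Ga} and Hillman \cite[Theorem 2.5]{Hi}.
\item If $\cd G=2$ and $N$ is finitely \emph{presented}, then $N$ is free, by Bieri \cite{Bi}.
\item If $G/N\cong\Z$, then $N$ is free, by Kochloukova's solution of the Rapaport Strasser conjecture \cite{Ko}.
\item If $G$ is locally indicable, $\cd G=2$ and $b_2^{(2)}(G)=0$, then all finitely generated subgroups of $G$ have type $FP_2$, by Jaikin-Zapirain and Linton \cite{JL}.
\item There are analogues for pro-$p$ groups \cite{HS} and for profinite groups \cite{GJPZ}.
\end{itemize}

These results on freeness use finite presentability of $N$, a Novikov ring, or integrality of von Neumann dimensions. None of these is available in Theorem \ref{main}, where $G/N$ could a priori be an infinite torsion group.

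Our approach shares a feature with an argument of Cremaschi and Yarmola \cite[Section 3]{CY}. To recognize the fiber of a circle bundle after surgery on a knot, they show that one-relator quotients of sufficiently large surface groups have no center. They then control the identities among conjugates of the relator by lifting to a cover, where a left order on the deck group makes a map of chain groups injective. We likewise control normal subgroups through the injectivity of a boundary map in a cover. Our groups need not be orderable, so a trace takes the place of the order. Section \ref{proofs} begins with an outline.

\medskip
\noindent\textbf{Applications to links in Seifert fibered spaces.} Corollary \ref{murasugi} extends the first step of the fiber recognition in \cite{CY} from knots to links, and from circle bundles to Seifert fibrations. A \emph{system of slopes} on a $3$-manifold $M$ bounded by tori is a choice $s$ of one slope on each torus, and $M(s)$ denotes the corresponding Dehn filling.

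\begin{theorem}\label{links}
Let $M$ be a compact connected orientable $3$-manifold bounded by $k$ tori, with two systems of slopes $s_1$ and $s_2$. Suppose that, for $i=1,2$, the filling $M(s_i)$ is Seifert fibered over an orientable base of genus $g_i$, where $k\leq 2g_i-3$. Then the two regular fibers generate the same subgroup of $\pi_1(M)/\langle\!\langle s_1,s_2\rangle\!\rangle$, namely its center.
\end{theorem}

\noindent\textbf{Organization.} Section \ref{background} fixes notation and states the results that we quote. In Section \ref{proofs} we prove Theorem \ref{main}, treating finite and infinite $N$ separately, and deduce the two corollaries. Section \ref{application} contains the proof of Theorem \ref{links}.

\section{Background}\label{background}

All modules are left modules. For a connected complex $X$, we write $\wt X$ for the universal cover, $C_i(\wt X)$ for its integral cellular chains, and $Z_1$ for $1$-cycles. A finite presentation of deficiency $d$ has a presentation $2$-complex $X$ with $\chi(X)=1-d$.

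\subsection*{Stable finiteness}
Kaplansky's theorem states that for any group $G$, square matrices over $\C G$ with $ab=1$ also satisfy $ba=1$, see \cite{Mo}. This property passes to $\Q G$. It also passes to $\Lambda=\eps\Q G$ for any central idempotent $\eps$, as one sees by adding $(1-\eps)I$ to both matrices. Hence a surjective endomorphism of $\Lambda^n$ is injective, and so
\begin{equation}\label{stable}
\Lambda^n\cong\Lambda^n\oplus P\quad\text{implies}\quad P=0.
\end{equation}

\subsection*{Von Neumann dimension}
Let a countable group $H$ act freely on a countable set $\Sigma$, and let $\Sigma_0$ be a set of orbit representatives. If $V\subseteq\ell^2(\Sigma)$ is a closed $H$-invariant subspace with orthogonal projection $P_V$, then
\[\dim_H V=\sum_{\sigma\in\Sigma_0}\langle P_V\sigma,\sigma\rangle\in[0,\infty].\]
This number does not depend on $\Sigma_0$, is monotone in $V$, and is additive on direct sums. We use four further properties. The first three are in \cite[Theorem 1.12]{Lu}.

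\begin{enumerate}
\item[(D1)] $\dim_HV=0$ if and only if $V=0$.
\item[(D2)] If $f\colon V\to\ell^2(\Sigma')$ is bounded and equivariant, then $\dim_HV=\dim_H\ker f+\dim_H\overline{f(V)}$.
\item[(D3)] If $V_1\subseteq V_2\subseteq\cdots$ have dense union in $V$, then $\dim_HV_i\to\dim_HV$.
\item[(D4)] If a permutation $g$ of $\Sigma$ normalizes $H$, then $\dim_H gV=\dim_HV$.
\end{enumerate}

Property (D4) holds because $P_{gV}=gP_Vg^{-1}$ and $g\Sigma_0$ is again a set of orbit representatives.

Let $X$ be a finite connected $2$-complex whose fundamental group $G$ is infinite. The boundary map extends to a bounded operator $\partial^{(2)}\colon\ell^2C_2(\wt X)\to\ell^2C_1(\wt X)$. The $\ell^2$-Euler characteristic formula \cite[Theorem 1.35]{Lu} reads
\begin{equation}\label{euler}
\chi(X)=\dim_G\ker\partial^{(2)}-b_1^{(2)}(G).
\end{equation}
We have $b_1^{(2)}(G)=0$ if $G$ has an infinite amenable normal subgroup \cite{CG}. The same is true if $G$ has an infinite, finitely generated normal subgroup of infinite index \cite[Th\'eor\`eme 6.8]{Ga}.

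\subsection*{Ends and cohomological dimension}
A finitely generated group of cohomological dimension at most $1$ is free \cite{St}. By Dunwoody \cite{Du}, a finitely presented group splits as a finite graph of groups with finite edge groups and with vertex groups having at most one end. The vertex groups are finitely presented, and if they are all finite then the group is virtually free. Therefore a finitely presented group that is not virtually free has a finitely presented one-ended subgroup.

If $H$ is finitely generated and one-ended, then $H^i(H;\Z H\otimes W)=0$ for $i=0,1$ and every abelian group $W$. If $H$ is finitely presented and $d=\cd H\leq2$, then $H$ has type $FP$, and so $H^d(H;\Z H)\neq0$, see \cite[Section VIII.6]{Br}.

\section{Normal subgroups in positive deficiency}\label{proofs}

In this section we establish the main theorem, which we first recall.

\begin{mainthm}
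Let $G$ be a finitely presented group with $\df(G)\geq 1$, and let $N$ be a non-trivial finitely generated normal subgroup of infinite index. Then $\df(G)=1$, $\cd G=2$, the group $N$ is free, and $G/N$ is virtually free. Moreover, either $N\cong \Z$ or $G/N$ is virtually $\Z$.
\end{mainthm}

\noindent\textbf{Proof Outline.} Let $X$ be a presentation complex with $\chi(X)\leq0$. If $N$ is finite, we keep only the part of the chain complex of $\wt X$ on which $N$ has no invariants. There the top boundary map is injective, so $N$ acts trivially on $\pi_2(X)$. This is incompatible with the homology of a finite cyclic group, see Theorem \ref{finite}.

If $N$ is infinite, the top boundary map is injective on all $\ell^2$-chains. Each cycle in the Cayley graph of $N$ then bounds a unique $2$-chain, and these chains span a space of finite von Neumann dimension over $N$. We slide the cycles a long way in two opposite directions in $G/N$ and compare the results. This shows that all the $2$-chains lie within a bounded distance of $N$, see Proposition \ref{near}. Sliding once more proves that $N$ is free, see Theorem \ref{free}.

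\medskip
We start with finite subgroups. The device of changing rings so that the low-degree homology vanishes, and then applying stable finiteness, is due to Rosset \cite{Ro} in the case of torsion-free abelian normal subgroups.

\begin{theorem}\label{finite}
Let $X$ be a finite connected $2$-complex. If $G=\pi_1(X)$ has a non-trivial finite normal subgroup, then $\chi(X)\geq1$.
\end{theorem}

\begin{proof}
Let $F$ be such a subgroup, and suppose that $\chi(X)\leq0$. Write $\pi=H_2(\wt X;\Z)$. This is a subgroup of $C_2(\wt X)$, so it is torsion-free.

\medskip
\noindent\textbf{Claim.} $F$ acts trivially on $\pi$.

\medskip
\noindent\emph{Proof of Claim.} Since $F$ is normal, the element
\[\eps=1-\frac1{|F|}\sum_{f\in F}f\]
is a central idempotent of $\Q G$. Put $\Lambda=\eps\Q G$ and $D_i=\eps\, C_i(\wt X;\Q)$. Then $D_i\cong\Lambda^{n_i}$, where $n_i$ is the number of $i$-cells of $X$, and $H_i(D)=\eps H_i(\wt X;\Q)$. We have $H_0(D)=0$ because $\eps$ annihilates the trivial module, and $H_1(D)=0$ because $\wt X$ is simply connected. So the sequence
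\[0\to H_2(D)\to D_2\to D_1\to D_0\to0\]
is exact. As the $D_i$ are free, it splits, and $D_0\oplus D_2\cong D_1\oplus H_2(D)$.

Let $n=n_0+n_2$. The assumption $\chi(X)\leq0$ says that $n_1\geq n$, and we get
\[\Lambda^n\cong\Lambda^n\oplus\Lambda^{n_1-n}\oplus H_2(D).\]
By \eqref{stable}, $H_2(D)=0$. Thus every element of $H_2(\wt X;\Q)=\pi\otimes\Q$ equals its average over $F$. Since $\pi$ is torsion-free, the claim follows. \hfill$\square$

\medskip
Choose a subgroup $E\leq F$ of prime order $p$. In the exact sequence
\[0\to\pi\to C_2(\wt X)\to C_1(\wt X)\to C_0(\wt X)\to\Z\to0,\]
the three chain groups are free $\Z E$-modules. Dimension shifting identifies $H_3(E;\Z)$ with the kernel of the map of coinvariants $\pi_E\to C_2(\wt X)_E$. By the claim, $\pi_E=\pi$, which is torsion-free. But $H_3(E;\Z)\cong\Z/p$, a contradiction.
\end{proof}

We turn to infinite subgroups, for which the main step is the following.

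\begin{theorem}\label{free}
Let $X$ be the complex of a finite presentation of a group $G$, with generating set $S$, and assume that $\partial^{(2)}$ is injective. Let $N$ be a normal subgroup of infinite index that is generated by a subset $S_N\subseteq S$. Then $N$ is free.
\end{theorem}

The hypotheses of Theorem \ref{free} remain in force until its proof is complete. They imply that $H_2(\wt X)=0$. Hence $\partial\colon C_2(\wt X)\to Z_1(\wt X)$ is an isomorphism of $\Z G$-modules. We denote its inverse by $\varphi$, and call $\varphi(a)$ the \emph{filling} of the cycle $a$.

Give $Q=G/N$ the left-invariant word metric $d$ defined by $S$. Write $B_r(A)$ for the closed $r$-neighborhood of a point or subset $A$ of $Q$. The group $G$ acts on $Q$ by isometries, and $N$ acts trivially.

The $1$-skeleton of $\wt X$ is the Cayley graph of $G$, with an edge from $x$ to $xs$ for each $x\in G$ and $s\in S$. Choose a vertex on each $2$-cell $\sigma$ of $\wt X$, equivariantly under $G$, and let $p(\sigma)\in Q$ be its image. A $2$-chain \emph{lies over} $A\subseteq Q$ if $p(\sigma)\in A$ for every cell $\sigma$ in its support.

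For $q\in Q$, let $T_q$ be the subgraph whose vertices are the elements of the coset $q$, and whose edges are those labelled by $S_N$. Then $gT_q=T_{gq}$. In particular each $T_q$ is $N$-invariant, and $T=T_1$ is the Cayley graph of $N$.

Our first lemma slides cycles from one of these graphs to another. Cycles may become very long in the process, but the chains they sweep out stay close to the chosen path in $Q$.

\begin{lemma}\label{slide}
There is a constant $c\geq0$ with the following property. For every edge path $\gamma=(q_0,\dots,q_m)$ in $Q$, there are $\Z N$-linear maps
\[\tau\colon Z_1(T_{q_0})\to Z_1(T_{q_m})\quad\text{and}\quad h\colon C_1(T_{q_0})\to C_2(\wt X)\]
such that every chain in the image of $h$ lies over $B_c(\gamma)$, and
\[\varphi(a)=h(a)+\varphi(\tau a)\quad\text{for all }a\in Z_1(T_{q_0}).\]
\end{lemma}

\begin{proof}
Fix $s\in S^{\pm1}$. For each $t\in S_N$, choose a word $w_{s,t}$ in $S_N^{\pm1}$ that represents $s^{-1}ts$. If $e$ is the edge from $x$ to $xt$, let $\tau_s(e)$ be the $1$-chain given by the path that starts at $xs$ and reads $w_{s,t}$. This path ends at $xts$. Let $\rho_s(x)$ be the $1$-chain given by the edge traversed from $x$ to $xs$, and extend $\rho_s$ linearly to $0$-chains. Then $e+\rho_s(\partial e)-\tau_s(e)$ is a cycle, and we set
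\[h_s(e)=\varphi\bigl(e+\rho_s(\partial e)-\tau_s(e)\bigr).\]

Both $\tau_s$ and $h_s$ extend to $\Z G$-linear maps on $\bigoplus_qC_1(T_q)$. The map $\tau_s$ sends $C_1(T_q)$ to $C_1(T_{qs})$. It preserves cycles, because $\partial\tau_s(e)$ is the right translate of $\partial e$ by $s$. For a cycle $a$ we have $\rho_s(\partial a)=0$, and so
\begin{equation}\label{onestep}
h_s(a)=\varphi(a)-\varphi(\tau_sa).
\end{equation}
There are finitely many choices of $s$ and finitely many $G$-orbits of edges. Hence there is a $c$ such that $h_s(e)$ lies over $B_c(q)$ for all $s$, all $q$, and all edges $e$ of $T_q$.

Now write $q_i=q_{i-1}s_i$ with $s_i\in S^{\pm1}$, and define
\[\tau=\tau_{s_m}\cdots\tau_{s_1},\qquad h=\sum_{i=1}^mh_{s_i}\tau_{s_{i-1}}\cdots\tau_{s_1}.\]
The $i$-th summand of $h$ takes values over $B_c(q_{i-1})$. Summing \eqref{onestep} along the path gives the required identity.
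\end{proof}

The next proposition is the heart of the argument. Vanishing of the second $\ell^2$-Betti number is used for a similar purpose in \cite{JL}. There the dimensions involved are integers. Here they are arbitrary real numbers, and we force one of them to vanish by bounding it by arbitrarily small ones.

\begin{proposition}\label{near}
For every $q\in Q$ and every $a\in Z_1(T_q)$, the filling $\varphi(a)$ lies over $B_{2c}(q)$.
\end{proposition}

\begin{proof}
By $G$-equivariance, it is enough to treat $q=1$. All dimensions below are taken over $N$.

For $q\in Q$, let $V_q\subseteq\ell^2C_2(\wt X)$ be the closed linear span of $\varphi(Z_1(T_q))$. It is $N$-invariant, and $gV_q=V_{gq}$. The injective operator $\partial^{(2)}$ maps $V_q$ into $\ell^2C_1(T_q)$. Since $T_q$ has $|S_N|$ orbits of edges under $N$, property (D2) gives
\begin{equation}\label{finitedim}
\dim V_q\leq|S_N|<\infty.
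\end{equation}

For $A\subseteq Q$, let $\Pi_A$ be the orthogonal projection of $\ell^2C_2(\wt X)$ that deletes all cells $\sigma$ with $p(\sigma)\in A$. It is $N$-equivariant, and its kernel consists of the chains that lie over $A$. Define
\[\delta(q,A)=\dim\overline{\Pi_AV_q}=\dim V_q-\dim(V_q\cap\ker\Pi_A),\]
where the second equality follows from (D2) and \eqref{finitedim}. Put $\delta_r=\delta(1,B_r(1))$. We record five properties.

\begin{enumerate}
\item[(i)] If $A\subseteq A'$, then $\delta(q,A')\leq\delta(q,A)$. Indeed, $\ker\Pi_A\subseteq\ker\Pi_{A'}$.

\item[(ii)] $\delta(q,A\cap A')\leq\delta(q,A)+\delta(q,A')$. Indeed, the operator $(\Pi_A,\Pi_{A'})$ has the same kernel as $\Pi_{A\cap A'}$, and it maps $V_q$ into $\overline{\Pi_AV_q}\oplus\overline{\Pi_{A'}V_q}$. Now apply (D2).

\item[(iii)] $\delta(q,B_r(q))=\delta_r$ for all $q$. Indeed, an element $g$ of the coset $q$ normalizes $N$ and carries $\Pi_{B_r(1)}V_1$ to $\Pi_{B_r(q)}V_q$, so (D4) applies.

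\item[(iv)] $\delta_r\to0$ as $r\to\infty$. Indeed, each filling has finite support, so the subspaces $V_1\cap\ker\Pi_{B_r(1)}$ have dense union in $V_1$. Now apply (D3) and \eqref{finitedim}.

\item[(v)] If $\gamma$ is an edge path from $1$ to $q$ and $B_c(\gamma)\subseteq A$, then $\delta(1,A)\leq\delta(q,A)$. Indeed, Lemma \ref{slide} gives $\Pi_A\varphi(a)=\Pi_A\varphi(\tau a)$ for all $a\in Z_1(T)$, and so $\overline{\Pi_AV_1}\subseteq\overline{\Pi_AV_q}$.
\end{enumerate}

Fix $r\geq 0$ and an integer $m>2r+c$. As $Q$ is infinite and finitely generated, it contains a geodesic segment $(q_{-m},\dots,q_m)$, and we may translate it so that $q_0=1$. Let $\gamma_\pm=(q_0,q_{\pm1},\dots,q_{\pm m})$ be its two halves, and set
\[A_\pm=B_c(\gamma_\pm)\cup B_r(q_{\pm m}).\]
By (v), (i) and (iii), in that order,
\begin{equation}\label{halves}
\delta(1,A_\pm)\leq\delta(q_{\pm m},A_\pm)\leq\delta\bigl(q_{\pm m},B_r(q_{\pm m})\bigr)=\delta_r.
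\end{equation}

Next we check that $A_+\cap A_-\subseteq B_{2c}(1)$. Every point of $A_-$ is within $r+c$ of $\gamma_-$, while $d(q_m,\gamma_-)=m>2r+c$. So $B_r(q_m)$ misses $A_-$, and in the same way $B_r(q_{-m})$ misses $A_+$. A point $u\in A_+\cap A_-$ is therefore within $c$ of both $q_i$ and $q_{-j}$, for some $i,j\geq0$. Then $i+j\leq2c$, so one of $i$ and $j$ is at most $c$. It follows that $d(u,1)\leq2c$.

Combining this inclusion with (i), (ii) and \eqref{halves}, we find
\[\delta_{2c}\leq\delta(1,A_+\cap A_-)\leq\delta(1,A_+)+\delta(1,A_-)\leq2\delta_r.\]
The constant $c$ does not depend on $r$, so (iv) gives $\delta_{2c}=0$. By (D1), $\Pi_{B_{2c}(1)}V_1=0$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
We will construct a $\Z N$-linear retraction from $C_1(T)$ onto $Z_1(T)$.

Choose $q\in Q$ with $d(1,q)>4c$, and apply Lemma \ref{slide} to a path from $1$ to $q$. Let $\omega\colon C_2(\wt X)\to C_2(\wt X)$ be the $\Z N$-linear projection that keeps only the cells over $B_{2c}(1)$. Let $a\in Z_1(T)$. By Proposition \ref{near}, $\varphi(a)$ lies over $B_{2c}(1)$, whereas $\varphi(\tau a)$ lies over the disjoint ball $B_{2c}(q)$. Applying $\omega$ to the identity $\varphi(a)=h(a)+\varphi(\tau a)$ gives $\varphi(a)=\omega h(a)$. Hence
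\begin{equation}\label{retract}
\partial\omega h(a)=a\quad\text{for all }a\in Z_1(T).
\end{equation}

The group $N$ acts freely on $\wt X$, so there is an $N$-equivariant retraction $\kappa_0$ from the vertices of $\wt X$ to those of $T$. Pick one edge $e$ from each $N$-orbit of edges outside $T$. Since $T$ is connected, we can choose $\kappa(e)\in C_1(T)$ with $\partial\kappa(e)=\kappa_0(\partial e)$. Together with the identity on $C_1(T)$, these choices define a $\Z N$-linear map $\kappa\colon C_1(\wt X)\to C_1(T)$ that takes cycles to cycles.

The composition $\kappa\partial\omega h$ maps $C_1(T)$ into $Z_1(T)$, and by \eqref{retract} it is the identity on $Z_1(T)$. Therefore $C_1(T)/Z_1(T)$ is a direct summand of the free module $C_1(T)$. This quotient is isomorphic to the augmentation ideal of $\Z N$, which is thus projective. So $\cd N\leq1$, and $N$ is free by Stallings' theorem.
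\end{proof}

Once $N$ is known to be free, the quotient is identified by a standard argument that goes back to Bieri \cite{Bi}. We include it for completeness.

\begin{lemma}\label{quotient}
Let $G$ be a finitely presented group with $\cd G\leq2$. If $N$ is a non-trivial, finitely generated, free normal subgroup, then $G/N$ is virtually free.
\end{lemma}

\begin{proof}
The group $G/N$ is finitely presented. If it is not virtually free, then it contains a finitely presented one-ended subgroup $Q_0$. The preimage $G_0\leq G$ of $Q_0$ is finitely presented and has $\cd G_0\leq2$.

As $N$ is infinite and free, $H^j(N;\Z G_0)=0$ for $j\neq1$. As $N$ is also finitely generated, $H^1(N;\Z G_0)$ is a direct sum of copies of $W=H^1(N;\Z N)$, one for each coset of $N$ in $G_0$. The group $Q_0$ permutes these summands freely and transitively, so $H^1(N;\Z G_0)\cong\Z Q_0\otimes W$. The Lyndon--Hochschild--Serre spectral sequence now gives
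\[H^i(G_0;\Z G_0)\cong H^{i-1}(Q_0;\Z Q_0\otimes W)=0\quad\text{for }i\leq2.\]
This contradicts the non-vanishing of $H^{d}(G_0;\Z G_0)$ for $d=\cd G_0$.
\end{proof}

We now assemble these results.

\begin{proof}[Proof of Theorem \ref{main}]
Take a presentation of $G$ that realizes $\df(G)$. For each element of a finite generating set of $N$, add a new generator together with a relator defining it. The deficiency is unchanged. So the resulting complex $X$ has $\chi(X)=1-\df(G)\leq0$, and $N$ is generated by a subset of the generators.

\medskip
\noindent\textbf{Case 1.} $N$ is finite.

This is impossible by Theorem \ref{finite}.

\medskip
\noindent\textbf{Case 2.} $N$ is infinite.

Gaboriau's theorem gives $b_1^{(2)}(G)=0$. By \eqref{euler} and (D1), it follows that $\chi(X)=0$ and that $\partial^{(2)}$ is injective. Thus $\df(G)=1$ and $X$ is aspherical, so $\cd G\leq2$. If $\cd G\leq1$, then $G$ would be a free group of Euler characteristic zero, that is, $G\cong\Z$. But $\Z$ has no non-trivial subgroup of infinite index. Hence $\cd G=2$.

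By Theorem \ref{free}, $N$ is free, say of rank $a\geq1$. By Lemma \ref{quotient}, the infinite group $G/N$ has a free subgroup of finite index, say of rank $b\geq1$. Its preimage in $G$ has Euler characteristic $(1-a)(1-b)$. This number is a multiple of $\chi(X)=0$, so $a=1$ or $b=1$.
\end{proof}

\begin{remark}
Both halves of the theorem fail in deficiency $0$. If $F_n$ is free of rank $n$, then $\Z/2\times F_n$ has a presentation with $n+1$ generators and $n+1$ relators, and it has a finite normal subgroup. The group $F_2\times F_2$ has a presentation with four generators and four relators. The kernel of the map to $\Z$ that sends each generator to $1$ is finitely generated, but it contains $\Z^2$ and so is not free.
\end{remark}

\begin{proof}[Proof of Corollary \ref{murasugi}]
Suppose that $\df(G)\geq1$ and that the center $Z(G)$ contains an element $z\neq1$. Put $N=\langle z\rangle$. By Theorem \ref{finite}, $G$ has no non-trivial finite normal subgroup, so $Z(G)$ is torsion-free. If $Z(G)$ has finite index in $G$, then $[G,G]$ is finite by Schur's theorem and hence trivial. In that situation $G$ is free abelian.

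If $N$ has finite index, it follows that $G\cong\Z$, which has deficiency $1$ and infinite cyclic center.

Otherwise Theorem \ref{main} shows that $\df(G)=1$, that $\cd G=2$, and that $G/N$ is virtually free. A central subgroup of a finitely generated virtually free group is finite or has finite index. If $Z(G)/N$ is finite, then $Z(G)$ is torsion-free, abelian and virtually cyclic, so $Z(G)\cong\Z$. If $Z(G)/N$ has finite index, then $G$ is free abelian of cohomological dimension $2$, so $G\cong\Z^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deftwo}]
By \eqref{euler}, $b_1^{(2)}(G)\geq\df(G)-1>0$. So every amenable normal subgroup is finite by \cite{CG}, and is then trivial by Theorem \ref{finite}.

Hillman \cite{Hi15} showed that the natural map from $G$ to its abstract commensurator has finite kernel when $\df(G)>1$. This kernel is therefore trivial. Finally, a group with trivial amenable radical and a non-zero $\ell^2$-Betti number is $C^*$-simple \cite[Theorem 1.5]{BKKO}.
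\end{proof}

\section{Application to links in Seifert fibered spaces}\label{application}

It remains to prove the following statement from the introduction.

\begin{applthm}
Let $M$ be a compact connected orientable $3$-manifold bounded by $k$ tori, with two systems of slopes $s_1$ and $s_2$. Suppose that, for $i=1,2$, the filling $M(s_i)$ is Seifert fibered over an orientable base of genus $g_i$, where $k\leq 2g_i-3$. Then the two regular fibers generate the same subgroup of $\pi_1(M)/\langle\!\langle s_1,s_2\rangle\!\rangle$, namely its center.
\end{applthm}

We need one lemma. For a closed surface and a single relator, it was proved in \cite[Section 3]{CY} by means of an HNN decomposition.

\begin{lemma}\label{orbifold}
Let $B$ be a closed orientable $2$-orbifold of genus $g$. Any quotient of $\pi_1^{\mathrm{orb}}(B)$ by the normal closure of $k\leq2g-3$ elements has trivial center.
\end{lemma}

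\begin{proof}
If $B$ has $n$ cone points, then the standard presentation of its group has $2g+n$ generators and $n+1$ relators. The quotient thus has deficiency at least $2g-1-k\geq2$, and Corollary \ref{murasugi} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{links}]
Let $\Gamma=\pi_1(M)/\langle\!\langle s_1,s_2\rangle\!\rangle$, and fix $i\in\{1,2\}$. Then $\Gamma$ is the quotient of $\pi_1(M(s_i))$ by the normal closure of the $k$ slopes of the other system. Both $M(s_i)$ and its base $B_i$ are orientable, so the regular fiber is central in $\pi_1(M(s_i))$. Its image $t_i$ is therefore central in $\Gamma$.

The group $\Gamma/\langle t_i\rangle$ is a quotient of $\pi_1^{\mathrm{orb}}(B_i)$ by the normal closure of $k$ elements, so its center is trivial by Lemma \ref{orbifold}. Hence the center of $\Gamma$ is exactly $\langle t_i\rangle$.
\end{proof}

\begin{remark}
The bound in Lemma \ref{orbifold} is sharp, since killing $2g-2$ of the standard generators of a genus $g$ surface group leaves $\Z^2$. Theorem \ref{links} compares the fibers only in the common quotient $\Gamma$, and we do not claim that these links are determined by their complements.
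\end{remark}

\end{document}
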